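\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\newcommand{\cita}{\scshape}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\St}{\mathcal S}
\newcommand{\W}{\mathfrak W}
\newcommand{\e}{\varepsilon}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem*{NoNumberTheorem}{Theorem}

\begin{document}

\title[Pseudo-Anosov flows up to surgery]
{Transitive pseudo-{\cita Anosov} flows are determined up to surgery by their separatrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the transitive pseudo-{\cita Anosov} flows of closed orientable $3$-manifolds up to orbit equivalence outside finitely many closed orbits. The only invariants are the orientability of the foliations and the numbers of half-leaves of the closed orbits that have at least three.

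We deduce the least genus of a {\cita Birkhoff} section of every such flow. It is zero whenever the foliations are not orientable. The proof rests on a continuous form of the {\cita Rauzy-Veech} coding.
\end{abstract}
\maketitle

\section{Introduction}

Outside finitely many closed orbits, a transitive pseudo-{\cita Anosov} flow in dimension three is the suspension of a pseudo-{\cita Anosov} homeomorphism of a surface~\cite{Fr83,Br}. The closure of the fiber is called a {\cita Birkhoff} section. One flow has infinitely many such sections, of unbounded genus. Two questions arise: which homeomorphisms describe the same flow, and how small can the genus be? \medskip

We answer both by viewing pseudo-{\cita Anosov} homeomorphisms as closed paths, into which cycles can be inserted and from which they can be erased. The simplest consequence is the following.

\begin{NoNumberTheorem}
A transitive pseudo-{\cita Anosov} flow on a closed orientable $3$-manifold whose foliations are not orientable has a {\cita Birkhoff} section of genus zero.
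\end{NoNumberTheorem}

It comes from a complete classification, stated below.

\subsection*{Almost equivalence}
Two flows are \emph{almost equivalent} if they become orbit equivalent after finitely many closed orbits are removed from each. {\cita Christy} \cite[Problem~3.54]{Ki} and {\cita Ghys} raised the problem of understanding this relation. {\cita Fried}~\cite{Fr83} asked whether every transitive {\cita Anosov} flow has a {\cita Birkhoff} section of genus one, with no hypothesis on its foliations. See~\cite{DS,Ts2} for the history. \medskip

Work has concentrated on {\cita Anosov} flows with orientable foliations, which form a single class according to the {\cita Fried-Ghys} conjecture. {\cita Minakawa} treated the suspensions (see {\cita Dehornoy \& Shannon}~\cite{DS}), and {\cita Dehornoy}~\cite{De} many geodesic flows. {\cita Tsang} proved that horizontal {\cita Goodman} surgery preserves the class of a transitive pseudo-{\cita Anosov} flow~\cite{Ts1}. He deduced the conjecture for return maps of {\cita Penner} type and on graph manifolds~\cite{Ts2,Ts3}. {\cita Barthelm\'e, Salmoiraghi \& Tsang}~\cite{BST} connect all these flows when a further operation, bicontact padding, is allowed.

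\subsection*{Singular orbits and non-orientable foliations}
Our subject is the general problem, in which the flow may have singular orbits and its foliations need not be orientable. We know of no earlier classification in either case.

For a closed orbit $\gamma$, let $\nu(\gamma)$ be the number of local unstable half-leaves along $\gamma$. It is the number of cycles of the first return map on the unstable separatrices. A regular orbit has $\nu=2$ (we call it \emph{untwisted}) or $\nu=1$. The \emph{defects} of a flow are the numbers $\nu(\gamma)\geq 3$, listed with multiplicity. Orientability of the foliations is understood away from the singular orbits.

\begin{Theorem}\label{theo:main}
Two transitive pseudo-{\cita Anosov} flows on closed orientable $3$-manifolds are almost equivalent if and only if they have the same defects and their foliations are both orientable or both non-orientable.
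\end{Theorem}

\begin{Theorem}\label{theo:genus}
Let $\nu_1,\dots,\nu_j\geq 3$ be integers, with $j\geq0$.
\begin{enumerate}
\item They are the defects of some transitive flow with non-orientable foliations. Every such flow has a {\cita Birkhoff} section of genus zero.
\item They are the defects of some transitive flow with orientable foliations if and only if all $\nu_i$ are even and $4$ divides $\sum(\nu_i-2)$. For every such flow, the least genus of a {\cita Birkhoff} section is $1+\frac14\sum(\nu_i-2)$.
\end{enumerate}
\end{Theorem}

The empty list gives the following answer to the question of {\cita Fried}. Its orientable half is the statement of the {\cita Fried-Ghys} conjecture.

\begin{Corollary}\label{cor:anosov}
A transitive {\cita Anosov} flow on a closed orientable $3$-manifold is almost equivalent to the suspension of $\pm\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with the sign $+$ exactly when its foliations are orientable. In both cases it has a {\cita Birkhoff} section of genus one with a linear return map.
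\end{Corollary}

\subsection*{{\cita Rauzy} diagrams and cylinder twists}
The starting point is the method of {\cita Boissy \& Lanneau}~\cite{BL}. Following {\cita Veech}~\cite{Ve}, they represent a homeomorphism that fixes a separatrix by a closed path in a {\cita Rauzy} diagram. The hyperelliptic diagram is a tree of cycles, so a closed path that enters a cycle has to complete it. They use this to bound dilatations from below.

We draw another conclusion from the same observation. Such a path is built by inserting cycles one inside another. Each cycle is a {\cita Dehn} twist, and by the theorem of {\cita Tsang} such twists do not change the class of the flow. Other diagrams are not trees, but every arrow still lies on a cycle. Paths therefore become invertible once the cycles are declared trivial, and what remains of a closed path is an element of a group. We carry this out with a continuous version of the diagram, which needs no fixed separatrix, and we compute the group when there are many simple zeroes.

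\subsection*{Outline of the proof}
\begin{enumerate}
\item[1.] The class of a suspension depends only on the conjugacy class of its closed {\cita Teichm\"uller} geodesic in the fundamental group of the stratum, modulo cylinder twists (Proposition~\ref{prop:loops}).
\item[2.] In a stratum with many simple zeroes, this quotient acts faithfully on the separatrices (Theorem~\ref{theo:strata}).
\item[3.] Adding transverse surfaces to the fiber, we give two flows with the same invariants sections with the same action on separatrices, and with as many simple zeroes as we wish (Section~\ref{sec:sections}).
\item[4.] Appendix~\ref{app:examples} provides a model in each class and proves Theorem~\ref{theo:genus}. Appendix~\ref{app:smooth} contains a smoothing lemma used in Step~1.
\end{enumerate}

\subsection*{Related results}
The idea of changing a fiber by a transverse surface is due to {\cita Fried} and {\cita Minakawa}. For Abelian differentials, Step~2 is close to what follows from two known results: the description of the monodromy of strata by {\cita Calderon \& Salter}~\cite{CS}, and the injectivity theorem of {\cita Salter}~\cite{Sa}. We give an independent proof that also covers quadratic differentials. It uses pencils in the manner of {\cita Zariski} and of {\cita Dolgachev \& Libgober}~\cite{DL}, and a quotient of the braid group studied by {\cita Moishezon} and {\cita Teicher}~\cite{Te}.

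We do not treat non-transitive flows or non-orientable manifolds, and we obtain no bound on the number of orbits removed.

\section{Background}

All surfaces and $3$-manifolds are oriented. We refer to~\cite{FLP} for pseudo-{\cita Anosov} theory.

\subsection{Flat surfaces and strata}
Let $k\in\{1,2\}$. A \emph{flat surface} is a compact {\cita Riemann} surface with a nonzero holomorphic $k$-differential $s$, which is not a square if $k=2$. Derivatives are taken in flat charts, up to sign if $k=2$. A \emph{prong} at a zero of order $d$ is a tangent vector $v$ such that $s=(z^d+\cdots)dz^k$ in a coordinate with $dz(v)=1$. There are $d+k$ of them. They point along the horizontal separatrices (the outgoing ones if $k=1$).

Let $\St$ be a connected component of a stratum and $\Gamma$ its orbifold fundamental group. Let $\W$ be the group of permutations of the prongs that commute with passing to the next prong at the same zero. Following the prongs along loops gives a homomorphism $\rho:\Gamma\to\W$.

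Shearing a flat cylinder through a full turn gives a loop, called a \emph{cylinder twist}. These loops generate a normal subgroup $N\subset\ker\rho$. We use the following standard fact.

\begin{itemize}
\item[(F)] Consider a family of stable curves over a disc, with sections of the $k$-th power of the dualizing sheaf, lying in $\St$ away from the center. Suppose that on the central curve the section does not vanish at the nodes and has zeroes of the same orders as in $\St$. Then a small loop around the center is a product of cylinder twists.
\end{itemize}
Indeed, each node opens into a long flat cylinder, and the rest of the surface is nearly constant along the loop.

Our pseudo-{\cita Anosov} homeomorphisms preserve the orientation of the surface. They may have singularities with one separatrix, and they include the hyperbolic automorphisms of the torus. We call one \emph{admissible} if it has singularities, none of them with one separatrix, and if
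\begin{itemize}
\item either it preserves an orientation of its foliations ($k=1$),
\item or some singularity has an odd number of separatrices ($k=2$).
\end{itemize}
It is then affine on a flat surface and defines a closed {\cita Teichm\"uller} geodesic, hence a conjugacy class in $\Gamma$. The image of this class under $\rho$ is the action on prongs.

\subsection{Sections and their types}\label{sec:types}
Let $\phi$ be pseudo-{\cita Anosov}. Choose finitely many closed orbits of its suspension, including the singular ones, and blow them up. We get a flow on a compact manifold $M$, with one boundary torus $T_\gamma$ for each chosen orbit. On $T_\gamma$ the unstable directions form $\nu(\gamma)$ parallel closed orbits. Let $\ell$ be the homology class of one of them, and choose $\mu\in H_1(T_\gamma)$ with $\mu\cdot\ell=1$.

We use the theory of cross sections of {\cita Fried}~\cite{Fr82,Fr83}. A primitive class $\alpha\in H^1(M;\Z)$ is dual to a connected cross section if and only if it is positive on the asymptotic cycle of every invariant probability measure. It is enough that it be positive on all closed orbits, including those of $\partial M$. After collapsing the boundary circles, the return map is pseudo-{\cita Anosov}, and its suspension is almost equivalent to that of $\phi$. We then also call the two homeomorphisms almost equivalent.

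The \emph{type} of $\alpha$ at $\gamma$ is the triple
$$(\nu,p,q)=(\nu(\gamma),\ \alpha(\mu)\bmod \alpha(\ell),\ \alpha(\ell)).$$
The orbit $\gamma$ gives $\gcd(p,q)$ points of the collapsed section, each with $\nu q/\gcd(p,q)$ separatrices. The type determines how the return map permutes these separatrices. The \emph{data} of a homeomorphism is the formal sum of the types of its singular orbits. Admissible homeomorphisms with the same $k$ and the same data have zeroes of the same orders, and their actions on prongs are conjugate in $\W$.

\begin{Lemma}\label{lm:homology}
Let $w\in H^1(M;\Z/2)$ be the obstruction to orienting the foliations. The untwisted regular closed orbits generate $\ker w\subset H_1(M;\Z)$. If $w\neq0$, there are infinitely many regular closed orbits with $\nu=1$.
\end{Lemma}

\begin{proof}
A connected finite cover of $M$ again carries a pseudo-{\cita Anosov} suspension, which is transitive. By the closing lemma, every element of a finite quotient of $H_1(M;\Z)$ is therefore represented by infinitely many regular closed orbits. This proves the second claim. If the first failed, the untwisted orbits would lie in a proper subgroup $L\subset\ker w$ of finite index. An orbit representing a nonzero element of $\ker w/L$ gives a contradiction.
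\end{proof}

The number $\nu(\gamma)$ counts the components of the germ of the set of points that tend to $\gamma$ in the past without leaving a small neighborhood. An almost equivalence thus preserves these numbers, whether or not $\gamma$ is removed. With Lemma~\ref{lm:homology}, this proves the ``only if'' part of Theorem~\ref{theo:main}.

\subsection{Horizontal surgery}
The following statement is Construction~1.1 and Theorem~1.3 of~\cite{Ts1}, applied to a curve in the fiber of a suspension (compare Corollary~1.5 there).

\begin{NoNumberTheorem}[{\cita Tsang}]
Let $\phi$ be admissible, affine on $X$ with derivative $\mathrm{diag}(\lambda,\lambda^{-1})$, $\lambda>1$. Let $c$ be a smooth simple closed curve avoiding the zeroes, whose slope is never $0$ or $\infty$. Suppose that for all $j\geq1$, wherever $\phi^j(c)$ meets $c$, its slope is smaller in absolute value than that of $c$. Let $T$ be the {\cita Dehn} twist along $c$ that turns the unstable direction towards $c$ without crossing the stable direction. Then $\phi T$ is isotopic to a pseudo-{\cita Anosov} homeomorphism almost equivalent to $\phi$.
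\end{NoNumberTheorem}

\section{Positive maps and pseudo-{\cita Anosov} homeomorphisms}

\subsection{Positive maps}
Call a matrix $B\in \mathrm{GL}_2^+(\mathbb R)$ \emph{positive} if its entries are nonnegative, $B$ does not decrease the $\ell^1$-norm on the first quadrant, and $B^{-1}$ does not decrease it on the second. Call it \emph{strict} if its entries are positive and both norms strictly increase. Strictness is an open condition. Positive matrices form a semigroup, and a product with a strict factor is strict. The matrices
$$U^t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad L^t=\begin{pmatrix}1&0\\t&1\end{pmatrix}\qquad(t\geq0)$$
are positive, and $A=UL$ is strict.

We consider homeomorphisms between surfaces of $\St$ that match the zeroes, are affine near them, and are diffeomorphisms elsewhere. Such a map is \emph{positive}, or \emph{strict}, if its derivative is so at every point. Positive maps take the place of paths in a {\cita Rauzy} diagram.

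A strict map $f:X\to X$ is uniformly hyperbolic away from the zeroes and linear near them, hence expansive. By~\cite{Hi,Le} it is pseudo-{\cita Anosov}. Its unstable leaves have positive slope, its stable leaves have negative slope, and its singularities are the zeroes, with one unstable separatrix in each sector of positive slope. Let $[f]$ be its almost equivalence class. Isotopic pseudo-{\cita Anosov} maps are conjugate, so $[f]$ depends only on the isotopy class of $f$.

\begin{Lemma}\label{lm:twist}
Let $f:X\to X$ be strict, and let $T$ be a positive map that is a {\cita Dehn} twist in a horizontal or vertical cylinder of $X$. Then $[fT]=[f]$.
\end{Lemma}

\begin{proof}
Let $c$ be a closed geodesic of the cylinder containing no periodic point of $f$. It is transverse to both foliations of $f$. For $j\geq1$, the direction of $f^j(c)$ lies strictly between that of $c$ and the unstable direction. In the flat structure in which $f$ is affine, $c$ is therefore a continuous monotone curve, and all its crossings with $f^j(c)$ have the sense required by {\cita Tsang}'s theorem. Lemma~\ref{lm:smooth} replaces it by a smooth curve to which that theorem applies. The twist $T$ has the required direction.
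\end{proof}

\subsection{Closed geodesics modulo cylinder twists}

\begin{Proposition}\label{prop:loops}
Let $\phi,\phi'$ be admissible, with closed geodesics in $\St$ that are conjugate in $\Gamma/N$. Then $\phi$ and $\phi'$ are almost equivalent.
\end{Proposition}

\begin{proof}
Call a surface \emph{rational} if all its saddle connections have holonomy in $\mathbb Q[i]$. Rational surfaces are dense in $\St$. For positive maps $f,f':X\to Y$ between rational surfaces, write $f\approx f'$ if $[gf]=[gf']$ for every strict $g:Y\to X$. Since $[\,\cdot\,]$ is invariant under cyclic permutation, this relation is compatible with composition. We work in the quotient category. Isotopic maps are equal there, and by Lemma~\ref{lm:twist} the twists $T$ are identities.

\smallskip\emph{Inverses.} On a rational surface the horizontal cylinders have rational moduli. So for some integer $a\geq1$, the matrix $U^a$ is the derivative of a product of twists in these cylinders. Hence the linear map $U:X\to UX$ is invertible in the quotient, with inverse $U^{a-1}$. This is the analogue of completing an arrow to a cycle. The same holds for $L$, and so for $A$. We also obtain on each rational surface a strict affine map $U^aL^b\approx \mathrm{id}$, which fixes all prongs.

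\smallskip\emph{Paths.} Call $h:X\to Y$ \emph{small} if $Dh$ is everywhere so close to the identity that $A\,Dh^{\pm1}$ and $A^2Dh^{\pm1}A^{-1}$ are strict. Put
$$\Phi(h)=A^{-1}\circ(Ah),$$
where $Ah:X\to AY$ is a strict map and $A^{-1}$ is the inverse in the quotient. If $h$, $h'$ and $h'h$ are small, then $A\circ(Ah')=(A^2h'A^{-1})\circ A$ is an identity between compositions of positive maps. It gives
$$A\circ(Ah')\circ A^{-1}\circ(Ah)=(A^2h'A^{-1})\circ(Ah)=A\circ(Ah'h).$$
Cancelling $A$ twice, we get $\Phi(h')\Phi(h)=\Phi(h'h)$.

Surfaces that are close in period coordinates are related by small maps, in the isotopy class given by the local marking. Subdividing paths and homotopies, with rational vertices, we extend $\Phi$ to a functor on the fundamental groupoid of $\St$ based at the rational points.

If $h$ is small and positive, then $\Phi(h)=h$. A twist in a horizontal cylinder of a rational surface is a product of small positive shears, so $\Phi$ sends its loop to the identity. Every cylinder twist is freely homotopic to such a loop, up to inversion. Thus $\Phi$ is trivial on $N$.

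\smallskip\emph{Closed geodesics.} Rotate the surface of $\phi$ by $\pi/4$. Its geodesic becomes the orbit of the matrices $\left(\begin{smallmatrix}\cosh t&\sinh t\\ \sinh t&\cosh t\end{smallmatrix}\right)$, which are strict for $t>0$. Cut it into small steps and move the vertices to very close rational points. The steps remain small and strict. So $\Phi$ sends the loop to a strict map $f$ isotopic to a conjugate of $\phi$. Define $f'$ from $\phi'$ in the same way.

By hypothesis $f'\approx hfh'$, where $h,h'$ are positive and inverse to each other in the quotient. With $g\approx\mathrm{id}$ strict, we find
$$[f']=[gf']=[ghfh']=[hfh']=[fh'h]=[f].\qedhere$$
\end{proof}

\subsection{Lengthening a closed path}

\begin{Lemma}\label{lm:long}
Let $\phi$ be admissible. There is a flat surface $Y$ with no horizontal saddle connection, and there are surfaces $Y'_n,Y''_n\to Y$ and affine maps
$$\psi'_n:Y'_n\to Y''_n,\qquad \psi''_n:Y''_n\to Y'_n,$$
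with the following properties. Their derivatives are diagonal, with horizontal expansion tending to infinity. The map $\psi''_n\psi'_n$ is almost equivalent to $\phi$ and has the same data.
\end{Lemma}

\begin{proof}
Take $f$ and $g=U^aL^b$ as in the previous proof, on the same rational surface. The strict maps $g^{3n}fg^n$ and $g^nfg^{3n}$ have the class and the data of $\phi$. The image by $f$ of the unstable foliation of $g$ has positive slope, so it is not the stable foliation of $g$. By the north-south dynamics of $g$ on projective measured foliations, the foliations of both maps converge to those of $g$. Their suitably normalized flat surfaces $Y'_n,Y''_n$ thus converge to the flat surface $Y$ of $g$. Let $\psi'_n$ and $\psi''_n$ be the affine maps isotopic to $g^nfg^n$ and $g^{2n}$.
\end{proof}

\section{Strata with many simple zeroes}

Fix $k$ and a nonempty list $\kappa=(d_1,\dots,d_r)$ of orders $d_i\geq2$. Let $\St$ be the stratum with \emph{special} zeroes of orders $\kappa$ and $n$ simple zeroes, where $n$ is large in terms of $\kappa$. It is connected~\cite{KZ,La}.

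\begin{Theorem}\label{theo:strata}
For $n$ large, $\ker\rho=N$. If $k=2$ then $\rho(\Gamma)=\W$. If $k=1$ then $\W=\rho(\Gamma)\cup\rho(\Gamma)e$, where $e$ exchanges the two prongs of any one simple zero.
\end{Theorem}

\subsection{Reduction to three lemmas}
A \emph{half twist} is a loop along which two simple zeroes are exchanged as in $(z^2-\e)dz^k$, with $\e$ turning once around $0$. It permutes their $2(k+1)$ prongs cyclically, and its square turns the prongs of each by one step.

Near a differential with one further zero of order $4$, the space of differentials with the given special zeroes is the product of a ball and a space of quartic polynomials. This defines a homomorphism from the braid group $B_4$ to $\Gamma$, which we call \emph{local}.

Let $\Gamma_0\subset\Gamma$ be the stabilizer of the prongs of the special zeroes. Let $\Gamma_2\subset\Gamma_0$ be the subgroup that also fixes the prongs of two simple zeroes $z_1,z_2$.

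\begin{Lemma}\label{lm:generation}
The group $\Gamma$ induces on the special prongs all the permutations that $\W$ does. The group $\Gamma_0$ is transitive on ordered pairs of prongs at distinct simple zeroes. The half twists form one conjugacy class of $\Gamma_0$, which generates $\Gamma_0/N$. All local homomorphisms are conjugate.
\end{Lemma}

\begin{Lemma}\label{lm:relations}
The following relations hold modulo $N$, where $\sigma$ is a half twist.
\begin{enumerate}
\item[(a)] In a local $B_4$, two half twists along arcs that cross once commute.
\item[(b)] If $k=2$, then $\sigma^6=1$.
\item[(c)] If $k=1$, then $\sigma^4=1$. Moreover $(\sigma_1\sigma_2)^3=1$ for some half twists $\sigma_1,\sigma_2$ with exactly one zero in common.
\end{enumerate}
\end{Lemma}

\begin{Lemma}\label{lm:central}
A half twist that exchanges $z_1$ and $z_2$ commutes with $\Gamma_2$ modulo $N$.
\end{Lemma}

We deduce the theorem before proving the lemmas.

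\begin{proof}[Proof of Theorem~\ref{theo:strata}]
Put $Q=\Gamma_0/N$ and $W=\rho(\Gamma_0)\subset \Z/(k+1)\wr S_n$. Since $\rho(\sigma)$ is a full cycle on the prongs of its two zeroes, its centralizer is generated by $\rho(\sigma)$ and by elements fixing these prongs. By Lemma~\ref{lm:central}, \emph{a half twist is determined in $Q$ by its image in $W$}. As half twists generate $Q$, the kernel $Z$ of $Q\to W$ is central.

View $W$ as a group of monomial matrices. Let $\sigma_i\in Q$ be the half twist that acts on the zeroes $i,i+1$ by $\left(\begin{smallmatrix}0&1\\ \zeta&0\end{smallmatrix}\right)$, where $\zeta$ is the rotation by one step. These matrices satisfy the braid relations. Each relation is an equality between two half twists, so it holds in $Q$. The conjugates of $\sigma_1$ by the group $\langle\sigma_i\rangle$ give every possible image of a half twist. Hence the $\sigma_i$ generate $Q$.

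Let $P\subset Q$ be the image of the pure braid group, so that $Q/P=S_n$. Its image in $W$ is generated by the simultaneous rotations of two zeroes. This image has order $2^{n-1}$ if $k=1$, and $3^n$ if $k=2$. We show that $P$ is no larger.

\emph{Case $k=1$.} All pairs of half twists with one common zero are conjugate in $W$, hence in $Q$. So $(\sigma_i\sigma_{i+1})^3=1$, which reads
$$\sigma_i^2\cdot\sigma_{i+1}\sigma_i^2\sigma_{i+1}^{-1}\cdot\sigma_{i+1}^2=1.$$
The three factors have order at most two, so they commute, and the middle one is $\sigma_i^2\sigma_{i+1}^2$. The same holds with $i$ and $i+1$ exchanged. Thus the $\sigma_i^2$ generate an Abelian normal subgroup of order at most $2^{n-1}$, which is $P$.

\emph{Case $k=2$.} The commutator $[\sigma_1^2,\sigma_2^2]$ lies in $Z$. Conjugation by $\sigma_1\sigma_2\sigma_1$ inverts it, and its cube is $[\sigma_1^6,\sigma_2^2]=1$. So it is trivial. Commutators in $P$ depend only on classes modulo $Z$, hence $P$ is Abelian. It is generated by the squares $\tau_{ij}$ of half twists between the zeroes $i$ and $j$, and $\tau_{ij}^3=1$. The element $\sigma_1^2\sigma_3^2$ commutes with $\sigma_2$ in $W$, hence in $Q$. This gives $\tau_{ij}\tau_{lm}=\tau_{il}\tau_{jm}$ for distinct indices. So $P$ is generated by the $n$ elements $\tau_{12},\dots,\tau_{1n},\tau_{23}$.

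In both cases $Z$ is trivial, that is, $\ker\rho=N$. We also found that $W$ is the whole wreath product if $k=2$, and a subgroup of index two not containing $e$ if $k=1$. The first claim of Lemma~\ref{lm:generation} completes the proof.
\end{proof}

\subsection{Proofs of the lemmas}
All effective divisors below have degree at most a constant $c$ that depends only on $\kappa$. The curves of gonality at most $c$ form a family of dimension at most $2g+2c-5$. For large genus $g$ it has codimension at least two. On any other curve, vanishing along such a divisor imposes independent conditions on $H^0(K^k)$.

\begin{proof}[Proof of Lemma~\ref{lm:generation}]
Let $d$ be one of the lists $\kappa$, $(\kappa,1,1)$, $(\kappa,4)$. Let $\mathcal B_d$ be the space of curves of gonality greater than $c$, with one marked point and one nonzero tangent vector for each entry of $d$. Its fundamental group is the mapping class group of a surface with boundary. The differentials that have the orders $d$ at the marked points, and the given vectors as prongs, form an affine bundle $E_d\to\mathcal B_d$.

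Let $\Delta_d\subset E_d$ be the locus where some other zero is multiple. It is the image of an affine bundle over the punctured universal curve, so it is an irreducible hypersurface. Its meridians are half twists.

The connected space $E_d\setminus\Delta_d$ is dense and {\cita Zariski} open in the cover of the corresponding stratum on which these prongs are marked, because that stratum is connected. So this cover is connected. The three lists give the two transitivity statements and the conjugacy of local homomorphisms.

The kernel of $\pi_1(E_d\setminus\Delta_d)\to\pi_1(E_d)=\pi_1(\mathcal B_d)$ is normally generated by a meridian. The mapping class group is normally generated by a nonseparating {\cita Dehn} twist. By (F), applied to an irreducible curve with one node, this twist comes from a cylinder twist. Therefore $\Gamma_0$ is generated by $N$ and the meridians of $\Delta_\kappa$. Likewise $\Gamma_2$ is generated by $N$ and the meridians of $\Delta_{(\kappa,1,1)}$.
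\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:relations}]
We use weighted homogeneous families of polynomials $G_t(x,y)$ and $f_t(x,y)$, in which $G_0$ has an isolated singularity at the origin.

\smallskip\emph{Passing to genus $g$.} Identify points of a smooth connected curve of large gonality so as to create this singularity, in arithmetic genus $g$. Deformations of a planar singularity extend to the compact curve. We get curves $X_t$, for small $t$, that contain the local curve $G_t=0$ and are smooth elsewhere.

Consider the sections of the $k$-th power of the dualizing sheaf that vanish to the orders $\kappa$ at chosen points, and on the local divisor $f_t=0$. The conditions are independent at $t=0$, so these sections form a vector bundle. A general section $s_t$ of this bundle equals
$$(\text{unit})\cdot f_t\,(dx/\partial_yG_t)^k$$
on the local curve. Elsewhere it has the special zeroes and simple zeroes.

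Let $\mathcal T$ be the set of parameters where $G_t=0$ and $f_t=0$ meet transversally. In our families the general singular curve has a single node. By (F), the meridians of the locus of singular curves lie in $N$. We obtain a homomorphism $\pi_1(\mathcal T)\to\Gamma_0/N$. By homogeneity, we may compute $\pi_1(\mathcal T)$ without assuming $t$ small.

\smallskip(a) Take
$$G_t=y^2-F(x),\qquad f_t=x^2+ay+b,$$
where $F$ is any monic cubic. For $a\neq0$, the zeroes correspond to the roots of
$$R(x)=(x^2+b)^2-a^2F(x)=x^4-a^2x^3+\cdots.$$
We may use $a$, $b$ and the three lower coefficients of $R$ as coordinates. Hence $\pi_1(\mathcal T\cap\{a\neq0\})=\Z\times B_4$. The factor $B_4$ is local, since $F$ has simple roots when $R$ has a quadruple root and $b$ is general.

When $a$ turns around $0$, with $b$ and $F$ fixed and general, the roots form two close pairs and each pair makes a full turn. This loop is $(1,\delta^2)$, with $\delta=\sigma_1\sigma_3$, and it is trivial in $\mathcal T$. So $\delta^2$ is central in the image of $B_4$. Now $(\sigma_2\delta)^2=(\delta\sigma_2)^2$ in $B_4$. It follows that $\sigma_2$ commutes with $\delta\sigma_2\delta^{-1}$. The arcs of these two half twists cross once, and all such pairs are conjugate.

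\smallskip(b), (c) Take $f_t=x$, and let $G_t$ be $G_0$ plus arbitrary monomials of lower weight, as in the table.
$$\begin{array}{c|c|c|c}
k&G_0&\text{weights of }x,y&\text{braid}\\ \hline
2&y^2-x^3&2,\ 3&\sigma^6\\
1&y^2-x^4&1,\ 2&\sigma^4\\
1&y^3-x^3&1,\ 1&(\sigma_1\sigma_2)^3
\end{array}$$
Here $\pi_1(\mathcal T)$ is the braid group of the roots of $G_t(0,y)$. Fix a general $t$ and let $\beta\in\C^*$ act by the weights. When $\beta$ turns once, the roots describe the braid in the last column.

In each line $x(dx/\partial_yG)^k$ has weight zero. So as $\beta\to0$, the stable limit of $X_{\beta\cdot t}$ is the union of the normalization of $X_0$ and the completed curve $G_t=0$. The limit of the differential has poles of order $k$ at the nodes and keeps its zeroes. By (F), the loop lies in $N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:central}]
By Lemma~\ref{lm:generation} it suffices to treat one half twist $\sigma$. Let $d=(\kappa,1,1)$. Over a {\cita Zariski} open subset of $\mathcal B_d$, the space $E_d\setminus\Delta_d$ is a locally trivial fibration. The fundamental group of a general fiber therefore has normal image in $\Gamma_2$. This image contains the meridians, so it generates $\Gamma_2/N$. By {\cita Zariski}'s theorem it is generated by the loops in a general line of the fiber. We show that these loops commute with $\sigma$ modulo $N$.

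Fix a curve, special points $p_i$ with tangent vectors, and a coordinate $z$ at another point $p$. For small $\e$, consider the differentials with the prescribed leading terms at the $p_i$ that have the form
$$(z^2-\e)\,h(z)\,dz^k,\qquad h\equiv1 \bmod (z^2-\e).$$
They form a holomorphic family of affine spaces. For $\e\neq0$ these are fibers of $E_d$, with $z_1,z_2=\pm\sqrt\e$.

Choose lines $s_\e+u\eta_\e$ in these spaces, holomorphic in $\e$ and general at $\e=0$. Thus $\eta_\e$ has order $d_i+1$ at $p_i$ and is divisible by $(z^2-\e)^2$. For fixed $\e\neq0$, an arbitrarily small perturbation makes the fiber and the line general, without affecting what follows. The circle described by $\e$ at $u=0$ is $\sigma$.

The line meets $\Delta_d$ at the finite critical values of $-s_\e/\eta_\e$. For $\e=0$ they are simple and lie in a disc $|u|<u_0$. For $\e\neq0$ the double pole at $p$ splits, and exactly one more critical value appears. After a change of $z$ and $\e$, we have $\eta_\e/s_\e=z^2-\e$ near $p$. The zeroes near $p$ are then given by
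$$z^2=\e,\qquad z^2=\e-1/u,$$
and the new critical value is $u=1/\e$.

Over $|u|\leq u_0$, the parameters $(u,\e)$ that give points of $\St$ form a topological product with the punctured $\e$-disc. So the loops in this disc commute with $\sigma$.

For the last loop, take $\e>0$ and go from $u_0$ to $1/\e$ along the real axis. If $u_0$ is large, the differentials $\eta_\e+s_\e/u$ stay close to $\eta_0$. Near $\eta_0$ the fundamental group is $B_4\times\Z^r$, with a local $B_4$ for the point $p$ and one factor $\Z$ for each $p_i$. Both $\sigma$ and the last loop lie in $B_4$. The first is the half twist along $[-\sqrt\e,\sqrt\e]$, and the second is the half twist along an imaginary segment through $0$. They commute by Lemma~\ref{lm:relations}(a).
\end{proof}

\section{Changing the section}\label{sec:sections}

\subsection{Two key lemmas}
Write $e(p,q)$ for the type $(2,p,q)$. We put $e(0,q)=0$, since this type is regular. For integers $t\neq0$ and $a\geq1$, let
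$$r(t,a)=e(-t,a)+e(t,a+|t|)+e(t,1+|t|).$$

\begin{Lemma}\label{lm:prescribe}
Let $\gamma_1,\dots,\gamma_j$ be closed orbits of a pseudo-{\cita Anosov} suspension, including the singular ones. Choose classes in $H^1(T_{\gamma_i};\Z)$, one of them primitive, with values $q_i>0$ on $\ell$ and with $\sum\nu(\gamma_i)q_i$ even. After blowing up finitely many further orbits, all regular and untwisted, there is a connected cross section that restricts to these classes.
\end{Lemma}

\begin{Lemma}\label{lm:stabilize}
Let $\phi$ be admissible with data $D$. For all $t$ and $a$, it is almost equivalent to an admissible homeomorphism with data $D+r(t,a)$. If $k=2$, the same holds for $D+D_*$, where $D_*$ consists of four fixed simple zeroes and does not depend on $\phi$.
\end{Lemma}

We first show that they imply the classification.

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Take two flows with the same defects $\nu_i$. Let $k=1$ if their foliations are orientable and $k=2$ otherwise. By~\cite{Fr83,Br} we may replace them by pseudo-{\cita Anosov} suspensions. Apply Lemma~\ref{lm:prescribe} to both, with the following types:
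\begin{itemize}
\item $(\nu_i,0,1)$ on the orbits with $\nu\geq3$;
\item the regular type $(2,0,1)$ or $(1,1,2)$ on the other singular orbits;
\item $(2,1,3)$ on one more untwisted orbit;
\item if $k=2$, the type $(1,1,3)$ on one or two more orbits with $\nu=1$, so that the parity condition holds.
\end{itemize}
The last orbits exist by Lemma~\ref{lm:homology}. We obtain admissible homeomorphisms with data $D_0+E$ and $D_0+E'$, where $E$ and $E'$ are sums of types $e(p,q)$.

Let $\mathcal A$ be the Abelian group generated by the $e(p,q)$, with the relations $r(t,a)=0$, and put $x=e(1,2)$. The relation $r(1,1)$ gives $2x=0$. By induction, the relations $r(\pm1,a)$ give $e(\pm1,q)\in\langle x\rangle$. In particular $e(t,1+|t|)\in\langle x\rangle$. For $0<p<q$, the relation $r(p,q-p)$ then expresses $e(p,q)$ in terms of $e(-p,q-p)$ and $x$. By induction on $q$ we get $\mathcal A=\langle x\rangle$.

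The map $e(p,q)\mapsto q-\gcd(p,q)\bmod2$ vanishes on the relations and not on $x$. So it is an isomorphism from $\mathcal A$ to $\Z/2$. The type $e(p,q)$ contributes $2(q-\gcd(p,q))$ to the {\cita Euler-Poincar\'e} sum $4g-4$. Hence $E=E'$ in $\mathcal A$. By Lemma~\ref{lm:stabilize}, we may assume that the two homeomorphisms have the same data.

Now add $r(1,1)=2x$ repeatedly if $k=1$, and $D_*$ if $k=2$. Only fixed simple zeroes are created. Eventually both closed geodesics lie in one stratum to which Theorem~\ref{theo:strata} applies. Their images under $\rho$ are conjugate in $\W$. If $k=1$, each commutes with the exchange $e$ at one of its fixed simple zeroes. So in both cases they are conjugate in $\rho(\Gamma)=\Gamma/N$. Proposition~\ref{prop:loops} concludes the proof.
\end{proof}

\subsection{A transverse surface}
Both lemmas use a variant of {\cita Fried}'s pair of pants. A \emph{rectangle} is an embedded flat rectangle in a fiber of the suspension, with horizontal and vertical sides, no singularity, and a chosen chart. A \emph{transition} from $R$ to $R'$ is a map given by the flow, from a subrectangle of $R$ of full height (its \emph{column}) onto a subrectangle of $R'$ of full width (its \emph{row}). It is \emph{direct} if its derivative is a positive diagonal matrix, and \emph{reversed} otherwise.

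Take direct transitions $u_0,u_1$ from $R$ to $R'$. Take transitions $v_0,v_1$ from $R'$ to $R$, both direct or both reversed. In $R$, assume that the column of $u_0$ is left of that of $u_1$, and the row of $v_0$ is below that of $v_1$. In $R'$, assume one of the following:
\begin{itemize}
\item[$(+)$] the row of $u_0$ is below that of $u_1$, and the column of $v_0$ is left of that of $v_1$;
\item[$(-)$] both orders are the opposite ones.
\end{itemize}

Let $a_{ij}\in R$ be the fixed point of $v_ju_i$, let $b_{ij}=u_i(a_{ij})$, and let $\gamma_{ij}$ be their orbit. The points $a_{ij}$ span an embedded quadrilateral $\Pi\subset R$, and the points $b_{ij}$ span one $\Pi'\subset R'$. The map $u_i$ sends the side $a_{i0}a_{i1}$ to $b_{i0}b_{i1}$, and $v_j$ sends $b_{0j}b_{1j}$ to $a_{0j}a_{1j}$.

Join these sides by the four strips that they sweep under the flow. In both cases $(\pm)$, the two quadrilaterals lie on opposite sides of each strip. So the strips can be tilted to give an immersed surface, positively transverse to the flow, with boundary on the $\gamma_{ij}$.

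Blow up these orbits, and let $\beta$ be the dual class. It vanishes on the torus of every orbit that misses $R\cup R'$. It is nonnegative on invariant measures, and it is at least their flux through the interior of $\Pi$.

\begin{Lemma}\label{lm:slopes}
Suppose that the four orbits are distinct and that each meets $R$ once and $R'$ once.
\begin{enumerate}
\item If the $v_j$ are direct, take for $\mu$ the meridian. For each $i$, the pair $(\beta(\mu),\beta(\ell))$ is $(-\epsilon,0)$ on one of $\gamma_{i0},\gamma_{i1}$ and $(\epsilon,1)$ on the other. The sign $\epsilon=\pm1$ is opposite in the cases $(+)$ and $(-)$.
\item If the $v_j$ are reversed, in case $(+)$, each of the four orbits has $\nu=1$ and $\beta(\ell)=1$, and $\beta$ is $\pm1$ on its meridian.
\end{enumerate}
\end{Lemma}

\begin{proof}
The boundary of the surface runs once along each orbit. It runs in one direction along $\gamma_{00},\gamma_{11}$ and in the other along $\gamma_{01},\gamma_{10}$. This gives the values on the meridians.

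Along a strip, the direction of a side stays in one quadrant. So $\nu\beta(\ell)$ is the number of horizontal directions inside the angle of $\Pi$ at $a_{ij}$ and the angle of $\Pi'$ at $b_{ij}$. Orient each side by increasing index.

With direct transitions and $(+)$, all sides point into the first quadrant. The angles with indices $00$ and $11$ contain no horizontal direction, and those with indices $01$ and $10$ contain one each. With $(-)$ all sides have negative slope, and the two pairs of indices exchange roles.

With reversed $v_j$ and $(+)$, the sides $a_{i0}a_{i1}$ and $b_{i0}b_{i1}$ point into the first quadrant. The sides $a_{0j}a_{1j}$ point into the fourth, and the sides $b_{0j}b_{1j}$ into the second. For each $ij$, exactly one of the two angles contains a horizontal direction, and it contains only one.
\end{proof}

\subsection{Proofs of the key lemmas}
Transitions come from minimality. If a horizontal foliation has no saddle connection, every long enough regular horizontal segment crosses a given rectangle. It crosses in both directions if the foliation is not orientable, by minimality in the orientation cover. This remains true on nearby flat surfaces. So a diagonal affine map with large expansion gives a direct transition between two given rectangles, for charts that are compatible when the foliation is orientable. In the non-orientable case it also gives a reversed one. Applying this to subrectangles, we can place the column and the row where we wish.

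\begin{proof}[Proof of Lemma~\ref{lm:prescribe}]
The chosen classes are dual to a system of curves on the tori $T_{\gamma_i}$. The value of $w$ on this system is $\sum\nu(\gamma_i)q_i\bmod 2$, which is zero. By Lemma~\ref{lm:homology}, the system is homologous to a combination of untwisted regular orbits. Blow these up. The homology gives a class $\alpha_0\in H^1(M;\Z)$ with the chosen restrictions.

Let $\mathcal K$ be the compact set of invariant probability measures on which $\alpha_0\leq0$. As $q_i>0$, no measure of $\mathcal K$ is carried by the tori $T_{\gamma_i}$. So its support projects to a set containing a point outside the $\gamma_i$. Take a rectangle $R=R'$ around this point that misses the $\gamma_i$. High even powers of the monodromy give direct transitions for which $\Pi$ contains the point in its interior. The orbits $\gamma_{ij}$ are then regular and untwisted.

By compactness, finitely many such surfaces have a total flux bounded below on a neighborhood of $\mathcal K$. Outside that neighborhood, $\alpha_0$ is bounded below by a positive constant. Blow up the boundary orbits of the surfaces, and let $\beta$ be the sum of their classes. For $m$ large, $\alpha_0+m\beta$ is positive on every invariant probability measure. It has the chosen restrictions, so it is primitive.
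\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:stabilize}]
Replace $\phi$ by the map $\psi''_n\psi'_n$ of Lemma~\ref{lm:long}, with $n$ large. Regard $Y'_n$ and $Y''_n$ as two fibers of its suspension. Choose disjoint rectangles $R_0,\dots,R_{a-1}$ in $Y$. They persist in both fibers. Let $R$ and $R'$ be the copies of $R_0$ in $Y'_n$ and $Y''_n$.

Let $u_1$ be a direct transition given by $\psi'_n$, and let $v_0,v_1$ be direct transitions given by $\psi''_n$. Let $u_0$ be a composition of direct transitions that visits both copies of $R_1$, then of $R_2$, and so on up to $R_{a-1}$, before reaching $R'$. We can arrange either $(+)$ or $(-)$. Lemma~\ref{lm:slopes} applies. The orbits $\gamma_{0j}$ have period $a$, and the orbits $\gamma_{1j}$ have period $1$.

Let $\alpha$ be the class of the fiber, and choose the case in which $\epsilon$ is the sign of $t$. The class $\alpha+|t|\beta$ is positive on all invariant probability measures, and it agrees with $\alpha$ at the old singular orbits. Its types at the new orbits are
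$$e(-t,a),\quad e(t,a+|t|),\quad e(-t,1)=0,\quad e(t,1+|t|).$$
It takes the value $1$ on one of the curves $\ell$, so it is primitive. This proves the first claim.

If $k=2$, take $a=1$, reversed $v_j$, and the case $(+)$. On each new torus, $\alpha+\beta$ takes the value $2+1=3$ on $\ell$ and $\pm1$ on the meridian. Each new orbit thus gives one fixed point with three separatrices. The four types are determined by the configuration alone.
\end{proof}

\appendix

\section{Examples in every class}\label{app:examples}

The proof of Theorem~\ref{theo:main} applies to all pseudo-{\cita Anosov} suspensions, including those with one-separatrix singularities. It also shows that each of them is almost equivalent to the suspension of an admissible homeomorphism, which is a pseudo-{\cita Anosov} flow on a closed manifold.

\begin{proof}[Proof of Theorem~\ref{theo:genus} and Corollary~\ref{cor:anosov}]
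\emph{Models.} By {\cita Masur \& Smillie}~\cite{MS}, there is a pseudo-{\cita Anosov} homeomorphism of the sphere with singularities of $\nu_1,\dots,\nu_j$ separatrices and with $4+\sum(\nu_i-2)$ singularities of one separatrix. If the conditions of (2) hold, there is also one with orientable foliations and exactly the singularities $\nu_1,\dots,\nu_j$, in genus $1+\frac14\sum(\nu_i-2)$. Take a power that fixes all separatrices and, in the second case, the orientations. Its suspension has the given defects.

\smallskip\emph{Transfer of the fiber.} By Theorem~\ref{theo:main}, any flow with the same invariants is almost equivalent to this model. An orbit equivalence preserves the homology classes of the closed orbits and of the curves $\ell$. So the class of the fiber of the model is positive on all closed orbits of the blown-up flow, and is dual to a cross section of it. Two fibers in the same class are homeomorphic. Blowing down gives a {\cita Birkhoff} section of the genus of the model. The same argument, with the models $\pm\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, proves the corollary.

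\smallskip\emph{Lower bound.} Suppose that the foliations are orientable. Then each point of a collapsed section has at least two separatrices, and the orbit with defect $\nu_i$ gives a point with at least $\nu_i$. Hence $4g-4\geq\sum(\nu_i-2)$.

\smallskip\emph{Parity.} In the orientable case each $\nu$ is even. The flow and the two foliations frame the blown-up manifold $M$, so they define a spin structure. On $T_\gamma$, this framing differs from the {\cita Lie} framing by no turn along $\ell$ and by $\nu/2$ turns along $\mu$. The associated quadratic form takes the value $1$ on $\ell$ and $1+\nu/2$ on $\mu$. Its {\cita Arf} invariant is therefore $(\nu-2)/2 \bmod 2$. The invariants of the boundary components of a compact spin $3$-manifold add up to zero. Thus $4$ divides $\sum(\nu_i-2)$.
\end{proof}

\section{Smoothing a monotone curve}\label{app:smooth}

The curve in Lemma~\ref{lm:twist} is only continuous in the flat structure of $f$. We show that this is enough. The case of a decreasing curve follows by reflection.

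\begin{Lemma}\label{lm:smooth}
Let $\phi$ be admissible and affine on $X$, with derivative $\mathrm{diag}(\lambda,\lambda^{-1})$, $\lambda>1$. Let $c$ be a simple closed curve without periodic points, which is locally the graph of a continuous, strictly increasing function. Suppose that for all $j\geq1$, wherever $\phi^j(c)$ meets $c$, it passes from above to below as $x$ increases. Then $c$ is isotopic, away from the zeroes, to a curve satisfying the hypotheses of {\cita Tsang}'s theorem.
\end{Lemma}

\begin{proof}
Let $\Sigma$ be a finite invariant set containing the zeroes. Pull $c$ tight in $X\setminus\Sigma$. We get a polygon $c_0$, which is a geodesic in the completion of the universal cover. If $\Sigma$ is dense enough, $c_0$ is close to $c$ and avoids the zeroes. It crosses no more leaves than $c$, so it is monotone. Two periodic points never lie on the same leaf, so its slopes lie in a compact interval $I\subset(0,\infty)$.

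The polygon $\phi^j(c_0)$ is the tight form of $\phi^j(c)$. Suppose that it passed from below $c_0$ to above it, possibly after a common segment. Push both polygons slightly off $\Sigma$, without bigons. They would still cross in that sense, at an essential crossing. Then $\phi^j(c)$ and $c$ would have a crossing of the same sign, which is excluded.

Develop $c_0$ as the graph of a function $y(x)$ with periodic derivative, and let it evolve by
$$y_t=y_{xx}/y_x.$$
The slopes remain in $I$ by the maximum principle. So the equation is uniformly parabolic, and it gives smooth curves $c_t$ for small $t>0$. They are simple and isotopic to $c$. The equation is invariant under $(x,y)\mapsto\pm(\lambda x,y/\lambda)$, so the curves $\phi^j(c_t)$ solve it too.

For large $j$, all slopes of $\phi^j(c_t)$ are below $I$. For the finitely many other $j$, the polygons have finitely many points or segments of contact. Around each, the difference of the two graphs solves a linear parabolic equation on an interval, and it is nonzero at the ends for small $t$. Initially it either does not change sign, or changes sign once, from positive to negative. The number of sign changes cannot increase, and by~\cite{An} the number of zeroes drops at every multiple zero. So for small $t>0$ the difference has either no zero, or one zero with negative derivative. This is the required inequality of slopes.
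\end{proof}

\begin{thebibliography}{BST}
\bibitem[An]{An} S.~Angenent, \emph{The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. 390 (1988).
\bibitem[BST]{BST} T.~Barthelm\'e, F.~Salmoiraghi, C.~C.~Tsang, \emph{There is only one transitive Anosov flow (in dimension 3, with orientable foliations, up to bicontact padding and Goodman surgeries)}, arXiv:2611.00977.
\bibitem[BL]{BL} C.~Boissy, E.~Lanneau, \emph{Pseudo-Anosov homeomorphisms on translation surfaces in hyperelliptic components have large entropy}, arXiv:1005.4148.
\bibitem[Br]{Br} M.~Brunella, \emph{Surfaces of section for expansive flows on three-manifolds}, J. Math. Soc. Japan 47 (1995).
\bibitem[CS]{CS} A.~Calderon, N.~Salter, \emph{Framed mapping class groups and the monodromy of strata of Abelian differentials}, arXiv:2002.02472.
\bibitem[De]{De} P.~Dehornoy, \emph{Genus one Birkhoff sections for geodesic flows on orbifolds}, arXiv:2603.23000.
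\bibitem[DS]{DS} P.~Dehornoy, M.~Shannon, \emph{Almost equivalence of suspension Anosov flows}, arXiv:1910.08457.
\bibitem[DL]{DL} I.~Dolgachev, A.~Libgober, \emph{On the fundamental group of the complement to a discriminant variety}, Lecture Notes in Math. 862 (1981).
\bibitem[FLP]{FLP} A.~Fathi, F.~Laudenbach, V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).
\bibitem[Fr1]{Fr82} D.~Fried, \emph{The geometry of cross sections to flows}, Topology 21 (1982).
\bibitem[Fr2]{Fr83} D.~Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps}, Topology 22 (1983).
\bibitem[Hi]{Hi} K.~Hiraide, \emph{Expansive homeomorphisms of compact surfaces are pseudo-Anosov}, Osaka J. Math. 27 (1990).
\bibitem[Ki]{Ki} R.~Kirby (ed.), \emph{Problems in low-dimensional topology}, in Geometric Topology, AMS/IP (1997).
\bibitem[KZ]{KZ} M.~Kontsevich, A.~Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. 153 (2003).
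\bibitem[La]{La} E.~Lanneau, \emph{Connected components of the strata of the moduli spaces of quadratic differentials}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
\bibitem[Le]{Le} J.~Lewowicz, \emph{Expansive homeomorphisms of surfaces}, Bol. Soc. Brasil. Mat. 20 (1989).
\bibitem[MS]{MS} H.~Masur, J.~Smillie, \emph{Quadratic differentials with prescribed singularities and pseudo-Anosov diffeomorphisms}, Comment. Math. Helv. 68 (1993).
\bibitem[Sa]{Sa} N.~Salter, \emph{Fundamental groups of strata of abelian differentials of low codimension}, arXiv:2509.25357.
\bibitem[Te]{Te} M.~Teicher, \emph{On the quotient of the braid group by commutators of transversal half-twists and its group actions}, Topology Appl. 78 (1997).
\bibitem[Ts1]{Ts1} C.~C.~Tsang, \emph{Horizontal Goodman surgery and almost equivalence of pseudo-Anosov flows}, arXiv:2401.01847.
\bibitem[Ts2]{Ts2} C.~C.~Tsang, \emph{Examples of Anosov flows with genus one Birkhoff sections}, arXiv:2402.00229.
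\bibitem[Ts3]{Ts3} C.~C.~Tsang, \emph{From pseudo-Anosov flows on graph manifolds to totally periodic flows}, arXiv:2603.27362.
\bibitem[Ve]{Ve} W.~Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. 115 (1982).
\end{thebibliography}

\end{document}
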